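\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cO}{\mathcal O}

\title[Stably aperiodic minimizers]{Stably aperiodic minimizers of Lagrangian action functionals and Ma\~n\'e's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ma\~n\'e's conjecture predicts that, once a generic potential is added to a Tonelli Lagrangian, the action is minimized by a periodic orbit or an equilibrium. We show that it fails on every closed manifold of dimension at least three, for Lagrangians of any finite smoothness. For each $m\geq2$ we construct a $C^m$ Tonelli Lagrangian whose Ma\~n\'e set remains a solenoid for all $C^{m+2}$-small potentials and all small cohomology classes. In particular, the recent proof of the conjecture for $C^2$ Lagrangians in the $C^2$ topology does not extend to the $C^4$ topology.

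We also construct $C^\infty$ Lagrangians for which the conjecture fails in any prescribed Banach space of smooth potentials, and in the real-analytic topology. The same examples show that Aubry sets need not be generically hyperbolic.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Lagrangian dynamics}

R\'ios-Zertuche \cite{RZ} characterizes the Lagrangians whose action is minimized by a given closed measure, and points out that every closed probability measure minimizes some action. One can therefore hope for simple minimizers only when the Lagrangian is typical.

Ma\~n\'e \cite{M96} proved that, for a Tonelli Lagrangian $L$ on a closed manifold $M$ and a residual set of $V\in C^\infty(M)$, the minimizing measure of $L+V$ is unique. He conjectured that it is generically carried by a periodic orbit or an equilibrium \cite{M97}. A weaker form asks for this only on an open and dense set of cohomology classes; see \cite{Mas}. We follow the usual convention \cite{BC,DST} that a Tonelli Lagrangian is of class at least $C^2$. The simplest case of our result is the following.

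\begin{theorem}[Toy version of Theorem \ref{thm:main}]\label{thm:toy}
On every closed connected manifold of dimension at least $3$ there is a Tonelli Lagrangian $L$ such that, for all $V$ small enough in $C^4(M)$, no periodic orbit or equilibrium carries a minimizing measure of $L+V$.
\end{theorem}

In Theorem \ref{thm:main} the Lagrangian can be of class $C^m$ for any finite $m$, and the potentials need only two more derivatives. The cohomology class may vary, and the minimizers are described completely. The Lagrangian can be $C^\infty$ if the potentials range over a bounded subset of $C^\infty(M)$, which covers the Gevrey and analytic topologies.

We do not settle the case in which the Lagrangian is $C^\infty$ and the topology is also $C^\infty$, which is the one Ma\~n\'e originally had in view. Our construction needs the potentials to be more regular than the Lagrangian.

\subsection{The closing problem}

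Figalli and Rifford \cite{FR} closed Aubry sets by $C^1$-small potentials, and by $C^2$-small ones given a sufficiently regular critical subsolution. On surfaces, $C^2$-generic hyperbolicity was proved in \cite{CFR}, and $C^2$-generic periodicity in \cite{Con}. Du, Su and Thieullen \cite{DST} have now proved that, for every $C^2$ Tonelli Lagrangian in any dimension, the Aubry set is a single hyperbolic periodic orbit or equilibrium for an open and dense set of $C^2$ potentials. For $C^2$ Lagrangians in dimension at least three, their theorem and Theorem \ref{thm:toy} decide every integer $k\geq 2$ except $k=3$.

In the negative direction, a report of Massart \cite{Mas02} announced that periodic minimizers are not $C^4$-generic. His later paper \cite{Mas} treats the conjecture as open, shows that a naive closing procedure fails in $C^4$, and suggests that the conjecture is false in $C^k$ for $k>2$. It also records that the weak form holds on surfaces, so for that form our restriction on the dimension is sharp.

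Stable aperiodicity is known when the perturbations are restricted, as for time-periodic Lagrangians with time-independent potentials \cite[Appendix F]{DST}. In ergodic optimization, where the perturbation leaves the dynamics unchanged, typical periodicity fails for certain shift spaces \cite{HJXZ}. Herman's counterexample to the Hamiltonian closing lemma \cite{Her} rests on a rigid rotation vector. Our mechanism is different.

\subsection{Other remarks}

We start from a hyperbolic minimizing closed orbit. A small modification of the Lagrangian replaces it by a longer closed orbit in a thin tube around it, and we repeat this indefinitely. Nested tubes are a classical source of solenoids \cite{BF}, and we study them by renormalization in the spirit of Feigenbaum \cite{Fei}.

The difficulty is that a fixed potential is enormous compared with the deep modifications. We overcome it by designing each orbit so that the effect of a perturbation on the action of one full turn cancels, to first order in the perturbation and to high order in the endpoints (Proposition \ref{prop:cancel}). The idea of cancelling unknown static errors by a recursively designed sequence of moves is borrowed from dynamical decoupling in quantum control \cite{VKL,KL}. Here it has to be carried out along minimizing orbits, and it has to cancel positive definite errors too. Nonlinear terms make this possible.

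\section{Stably aperiodic minimizers}

Let $M$ be a closed connected smooth manifold. A \emph{Tonelli Lagrangian} is a $C^2$ function $L\colon TM\to\R$ that is superlinear and has positive definite Hessian on each fiber. Let $-\alpha$ be the minimum of $\int L\,d\mu$ over closed probability measures. By the \emph{action} of a curve we mean $\int(L+\alpha)\,dt$. A curve $\R\to M$ is \emph{semi-static} if each of its segments minimizes the action among all curves, of any duration, with the same endpoints. The \emph{Ma\~n\'e set} consists of the velocities of the semi-static curves.

We will use the following standard facts \cite{M97,CI,Fat}.
\begin{itemize}
\item Closed curves have nonnegative action.
\item The infimum of the action between two points is continuous on $M\times M$. Thus the segments of a semi-static curve have uniformly bounded action.
\item Semi-static curves solve the Euler--Lagrange equation and have energy $\alpha$.
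\item The Ma\~n\'e set is nonempty, compact and invariant. Minimizing measures are invariant and supported in the Aubry set, which is a compact invariant subset of the Ma\~n\'e set.
\end{itemize}

\begin{definition}
An \emph{odometer} is the map $x\mapsto x+1$ on $\varprojlim\Z/T_j\Z$, where $T_j$ divides $T_{j+1}$ and $T_j\to\infty$. A compact invariant set of a flow is a \emph{solenoid} if it has a global cross-section whose return map is conjugate to an odometer.
\end{definition}

A solenoid is minimal and uniquely ergodic, and it contains no periodic orbit or equilibrium.

\begin{theorem}\label{thm:main}
Assume that $\dim M\geq3$, and fix a norm on $H^1(M,\R)$.
\begin{enumerate}
\item\label{it:finite} For each integer $m\geq2$ there are a Tonelli Lagrangian $L$ of class $C^m$ and $\varepsilon>0$ such that the Ma\~n\'e set of $L+V-\eta$ is a solenoid whenever $\|V\|_{C^{m+2}}<\varepsilon$ and $\eta$ is a smooth closed $1$-form with $|[\eta]|<\varepsilon$.
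\item\label{it:smooth} Let $\mathcal B\subset C^\infty(M)$ be bounded in every $C^k$ norm. There are a Tonelli Lagrangian $L$ of class $C^\infty$ and $\varepsilon>0$ such that the same conclusion holds whenever $V\in\mathcal B$, $\|V\|_{C^4}<\varepsilon$ and $|[\eta]|<\varepsilon$.
\end{enumerate}
\end{theorem}

The finite-dimensional part of the proof is in Section \ref{sec:discrete}, and the Lagrangian is built in Section \ref{sec:continuous}.

\section{Discrete setting}\label{sec:discrete}

\subsection{Patterns}

Let $n=\dim M-1\geq2$, and let $B_R$ be the closed ball of radius $R$ about $0\in\R^n$. Let $A$ be the quarter turn in the first two coordinates, extended by the identity. Our model action is
\[S_*(z,z')=|z|^2+|z'|^2-\langle Az,z'\rangle .\]
It is positive definite, and $S_*\leq3$ on $B_1\times B_1$.

Write $\partial v(z,z')=v(z')-v(z)$. A function is \emph{trivial} if it is a constant plus $\partial v$ for a polynomial $v$. For a positive integer $l$, the symbol $O_l$ stands for a smooth function whose Taylor series at $0$ has no terms of degree less than $l$.

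\begin{definition}
A \emph{cycle} is a family of distinct points $x_t\in\operatorname{int}B_1\setminus\{0\}$, $t\in\Z/N\Z$, with $4\mid N$, for which there are numbers $a_t,b_t$ such that
\begin{equation}\label{eq:cycle}
S_*(x_s,x_t)+a_s+b_t\geq0,\quad\text{with equality exactly when }t=s+1.
\end{equation}
\end{definition}

This is an open condition on the points, and $x_t=A^te_1/2$ is a cycle of length $4$. It follows from \eqref{eq:cycle} that $a_t+b_t\geq-3$ and $|b_s-b_t|\leq3$.

\begin{lemma}\label{lem:unfold}
Let $(x_t)$ be a cycle of length $N_0$, and let $N$ be a multiple of $N_0$. There are vectors $d_t$ such that $(x_t+\epsilon d_t)_{t\in\Z/N\Z}$ is a cycle for all small $\epsilon>0$.
\end{lemma}

\begin{proof}
Take $d_t=A^t(\cos\frac{2\pi t}N,\sin\frac{2\pi t}N,0,\dots,0)$. The new points are distinct. If $t\equiv s+1\pmod{N_0}$, then $x_s=x_{t-1}$ and $x_t=x_{s+1}$, so each term of $S_*(x_s+\epsilon d_s,x_t+\epsilon d_t)$ that is linear in $\epsilon$ depends on only one of $s,t$. After changing $a_s,b_t$ by $O(\epsilon)$, the left side of \eqref{eq:cycle} for these pairs becomes
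\[\epsilon^2\Big(\cos\frac{2\pi}N-\cos\frac{2\pi(t-s)}N\Big).\]
This vanishes for $t=s+1$ and is otherwise positive, since $N_0\geq4$. For all other pairs the inequality remains strict when $\epsilon$ is small.
\end{proof}

Given a cycle, polynomials $U_t$ with $U_t(x_t)=a_t+b_t-10$, and a function $S(z,z')$, put
\[W_S(z_0,\dots,z_N)=\sum_{t=0}^{N-1}\big(S(z_t,z_{t+1})+U_t(z_t)+10\big).\]
Then $W_{S_*}$ vanishes at $\mathbf x=(x_0,\dots,x_{N-1},x_0)$.

Suppose that $\mathbf x$ is a critical point of $W_{S_*}$ in the interior variables $z_1,\dots,z_{N-1}$, with positive definite Hessian $J$. For $S$ close to $S_*$ in $C^2$ and small $y,y'$, there is a unique critical chain $z^S(y,y')$ near $\mathbf x$ with endpoints $x_0+y$ and $x_0+y'$. Set
\[F_S(y,y')=W_S\big(z^S(y,y')\big),\qquad \Lambda(g)=\sum_{t=0}^{N-1}g\big(z^{S_*}_t,z^{S_*}_{t+1}\big).\]
Thus $\Lambda$ is the derivative of $S\mapsto F_S$ at $S_*$.

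\begin{definition}
These data form a \emph{pattern of stiffness} $\kappa\in(0,1)$ if $F_{S_*}=\kappa S_*+\partial v+O_3$ for a polynomial $v$.
\end{definition}

With $H_t=4I+D^2U_t(x_t)$, the Hessian is given by
\begin{equation}\label{eq:jacobi}
(J\psi)_t=H_t\psi_t-A\psi_{t-1}-A^T\psi_{t+1}.
\end{equation}

Call a sequence of matrices $G_t$ \emph{admissible} if each $G_{t+1}^TG_t$ is symmetric positive definite. Equivalently, $G_{t+1}G_t^{-1}$ is symmetric positive definite. Repeating a term, or multiplying a term by a positive number, preserves admissibility.

Any two elements of $GL_n^+(\R)$ can be joined by an admissible sequence. Indeed, the products of positive definite matrices form a subgroup, which is normal by the polar decomposition. It contains the positive scalars and noncentral elements of $SL_n(\R)$, so it is the whole group.

\begin{lemma}\label{lem:frames}
Take a cycle of length $N$ and an admissible sequence $G_0=I,\dots,G_N=A$. Put $\Gamma_t=\sum_{s<t}(G_{s+1}^TG_s)^{-1}$, and assume $\Gamma_N=\kappa^{-1}I$ with $0<\kappa<1$. There is a pattern with quadratic $U_t$, $D^2U_t\geq-4I$, such that $F_{S_*}=\kappa S_*+\partial v$ and
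\begin{equation}\label{eq:chain}
z_t^{S_*}(y,y')=x_t+A^tG_t\big(y+\kappa\Gamma_t(A^{-1}y'-y)\big).
\end{equation}
\end{lemma}

\begin{proof}
Take $\nabla U_t(x_t)=-\partial_2S_*(x_{t-1},x_t)-\partial_1S_*(x_t,x_{t+1})$. Then $\mathbf x$ is critical and the linear part of $F_{S_*}$ is trivial. Put $Q_t=A^{t+1}G_{t+1}G_t^{-1}A^{-t-1}>0$ and
\begin{equation}\label{eq:hessians}
\begin{aligned}
H_t&=Q_{t-1}^{-1}+A^TQ_tA\qquad(0<t<N),\\
H_0&=Q_{N-1}^{-1}+A^TQ_0A+2\kappa I.
\end{aligned}
\end{equation}
In the variables $y_t=z_t-x_t$, the quadratic part of $W_{S_*}$ is then the sum of $\kappa|y_0|^2$, a trivial function of $(y_0,y_N)$, and
\begin{equation}\label{eq:squares}
\frac12\sum_{t=0}^{N-1}\big|Q_t^{-1/2}(y_{t+1}-Q_tAy_t)\big|^2 .
\end{equation}
In particular $J>0$.

The substitution $y_t=A^tG_t\xi_t$ turns \eqref{eq:squares} into $\frac12\sum|(G_{t+1}^TG_t)^{1/2}(\xi_{t+1}-\xi_t)|^2$. With fixed endpoints this is minimized by \eqref{eq:chain}, and the minimum is $\frac\kappa2|y_N-Ay_0|^2$. Adding $\kappa|y_0|^2$ gives $\kappa S_*$ up to a trivial function.
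\end{proof}

There is a simple way to meet the condition on $\Gamma_N$. Suppose that $G_{\tau-1}=G_{\tau+1}=I$, and let $\Gamma'$ be the sum of the terms of $\Gamma_N$ with $s\neq\tau-1,\tau$. For small $\kappa>0$, set
\begin{equation}\label{eq:dip}
G_\tau=2\kappa(I-\kappa\Gamma')^{-1}.
\end{equation}
Then $\Gamma_N=\kappa^{-1}I$.

Fix one such sequence and a cycle of the same length. As $\kappa\to0$ we get a family of patterns, which we call \emph{soft}. For these, $v$, $J^{-1}$ and the coefficients in \eqref{eq:chain} are bounded independently of $\kappa$. To see the bound on $J^{-1}$, put $y_0=y_N=0$ in \eqref{eq:squares}. The terms with $t\neq\tau-1,\tau$ control all $y_t$ except $y_\tau$, and the term $t=\tau-1$ controls $y_\tau$.

\subsection{Cancellation}

\begin{proposition}\label{prop:cancel}
For every $\ell\geq3$ there is a pattern such that $F_{S_*}=\kappa S_*+\partial v+O_\ell$ and, for every polynomial $g(z,z')$ of degree less than $\ell$, the function $\Lambda(g)$ is the sum of $O_\ell$ and a trivial function that depends linearly on $g$.
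\end{proposition}

We call this a \emph{cancelling pattern of order $\ell$}. Since $\Lambda$ sends trivial functions to trivial functions, we need only consider $g$ in a complement $\cP$ of the trivial functions within the polynomials of degree less than $\ell$. Put
\[f_t(g)=\partial_2g(x_{t-1},x_t)+\partial_1g(x_t,x_{t+1}).\]

The proof requires a controllability lemma. A \emph{stretch of length $q$} consists of points $x_0,\dots,x_q$ and symmetric matrices $H_1,\dots,H_{q-1}>2I$. Define $J$ by \eqref{eq:jacobi} for $0<t<q$. Let $\cJ$ be the space of solutions of $J\psi=0$, identified with $\R^{2n}$ through $(\psi_0,\psi_1)$. Let $\varphi(g)$ be a solution of $J\varphi=f(g)$ that is linear in $g$.

Denote by $\mathrm{Pol}_l$ the homogeneous polynomials of degree $l$. For $u_1,\dots,u_q\in\mathrm{Pol}_{l+1}(\R^n)$, define
\[\Theta_l(u)=\Big(\sum_tu_t(\psi_t),\quad g\mapsto\sum_t\langle\nabla u_t(\psi_t),\varphi_t(g)\rangle\Big),\]
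an element of $\mathrm{Pol}_{l+1}(\cJ)\oplus\operatorname{Hom}(\cP,\mathrm{Pol}_l(\cJ))$. Changing $\varphi$ adds to the second component a directional derivative of the first. Hence the surjectivity of $\Theta_l$ does not depend on the choice of $\varphi$.

\begin{lemma}\label{lem:stretch}
There is $q_0$, depending only on $n$ and $\ell$, with the following property. After an arbitrarily small perturbation, any points $x_0,\dots,x_{q_0}$ belong to a stretch for which $\Theta_l$ is onto for all $2\leq l<\ell$.
\end{lemma}

\begin{proof}
Normalize $\varphi_0=\varphi_1=0$, so that extending a stretch can only enlarge the images. The targets have fixed finite dimension. It therefore suffices to show that, if $\Theta_l$ is not onto for a stretch of length $q\geq1$, then some extension by three steps, with the new points in prescribed open sets, strictly enlarges its image.

Suppose instead that one nonzero functional annihilates the image for all these extensions. Given a basis $(g_i)_{i\geq1}$ of $\cP$, it consists of a functional $T_0$ on $\mathrm{Pol}_{l+1}(\cJ)$ and functionals $T_i$ on $\mathrm{Pol}_l(\cJ)$. Take $\xi\neq0$ and $u_{q+3}=\langle A\xi,\cdot\rangle^{l+1}$, with the other $u_t$ equal to zero. Writing $\omega(\psi)=\langle A\xi,\psi_{q+3}\rangle$, we get
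\begin{equation}\label{eq:annihilate}
T_0(\omega^{l+1})+(l+1)\sum_{i\geq1}T_i(\omega^l)\,\langle A\xi,\varphi_{q+3}(g_i)\rangle=0.
\end{equation}

Let $\chi\in\cJ$ satisfy $\chi_{q+3}=0$ and $\chi_{q+2}=\xi$. Summation by parts gives, for any sequence $\varphi$,
\begin{equation}\label{eq:green}
\langle A\xi,\varphi_{q+3}\rangle=\langle A\chi_{q-1},\varphi_q\rangle-\langle\chi_q,A\varphi_{q-1}\rangle-\sum_{t=q}^{q+2}\langle\chi_t,(J\varphi)_t\rangle .
\end{equation}
In particular, $\omega\in\cJ^*$ is the image of $(\chi_{q-1},\chi_q)$ under a linear isomorphism that does not depend on the extension.

We have $\chi_{t-1}=A^T(H_t\chi_t-A^T\chi_{t+1})$. Since $H_t>2I$, the norms $|\chi_t|$ increase as $t$ decreases from $q+2$, so these vectors are nonzero. The map $H\mapsto H\chi_t$ from symmetric matrices to $\R^n$ is thus onto. It follows that $(\chi_{q-1},\chi_q,\chi_{q+1},\chi_{q+2})$ fills an open set as $\xi,H_q,H_{q+1},H_{q+2}$ vary.

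By \eqref{eq:green}, the left side of \eqref{eq:annihilate} is a polynomial in these four vectors and the three new points, so it vanishes identically. The coefficient of $\chi_{q+2}$ shows that, for every $\omega$, the polynomial $g=\sum_{i\geq1}T_i(\omega^l)g_i$ satisfies
\[\partial_2g(z,z')+\partial_1g(z',z'')=0\quad\text{for all }z,z',z''.\]
Its mixed second derivatives then vanish, and substituting back shows that $g$ is trivial. Since $g\in\cP$, we get $g=0$. Powers of linear forms span the homogeneous polynomials, so $T_i=0$ for $i\geq1$. Now \eqref{eq:annihilate} gives $T_0=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cancel}]
By Lemmas \ref{lem:unfold} and \ref{lem:stretch}, there is a cycle of length $N_0>q_0$ that begins with a stretch for which all the $\Theta_l$ are onto. The map $g\mapsto(f_t(g))_{t\in\Z/N_0\Z}$ is injective on $\cP$, since otherwise we could take $\varphi(g)=0$ for some $g\neq0$.

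\emph{Terms of degree one.} Choose $K_1,\dots,K_p\in GL_n^+(\R)$ that span the space of matrices and have sum zero. For instance, multiply a basis contained in $GL_n^+(\R)$ by all diagonal sign matrices of determinant one. Every matrix is a combination of the $K_i$ with strictly positive coefficients.

Form an admissible sequence from the following disjoint pieces, in this order, joined by admissible connecting pieces.
\begin{itemize}
\item Matrices $G_0=I,\dots,G_{q_0}$ that produce the $H_t$ of the stretch through \eqref{eq:hessians}. They are determined by $Q_0=I$ and $Q_t=A(H_t-Q_{t-1}^{-1})A^T\geq I$.
\item For each $i$, a run of $N_0$ consecutive terms $G_t=s_tK_i$, with free parameters $s_t>0$.
\item Three terms $I,G_\tau,I$, with $G_\tau$ as in \eqref{eq:dip}.
\item The last term $G_N=A$. By repeating terms, we make $N$ a multiple of $N_0$.
\end{itemize}
Apply Lemma \ref{lem:frames} to this sequence and to the cycle $x_t+\epsilon d_t$ of Lemma \ref{lem:unfold}.

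The linear part of $\Lambda(g)$ is trivial if it vanishes for $y=y'$. By \eqref{eq:chain}, this holds for all $g\in\cP$ when
\begin{equation}\label{eq:orderone}
\sum_{t=0}^{N-1}M_t^TA^{-t}f_t=0\ \text{ in }\operatorname{Hom}(\cP,\R^n),\qquad M_t=G_t\big(I+\kappa\Gamma_t(A^{-1}-I)\big).
\end{equation}
Because $\kappa G_\tau^{-1}=\frac12(I-\kappa\Gamma')$, the left side is smooth in $(s,\kappa,\epsilon)$ up to $\kappa=0$.

At $\kappa=0$ we have $M_t=G_t$ for $t<\tau$, and $M_t$ is independent of $s$ for $t\geq\tau$. At $\epsilon=0$, the sequence $A^{-t}f_t$ has period $N_0$. By the choice of the $K_i$ and the injectivity of $(f_t)$, the left side of \eqref{eq:orderone} at $\kappa=\epsilon=0$ is an affine function of $s$ that maps the open positive orthant onto $\operatorname{Hom}(\cP,\R^n)$. The implicit function theorem gives a solution with $\kappa,\epsilon>0$ arbitrarily small. We take $\epsilon$ small enough that the $\Theta_l$ remain onto.

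\emph{Terms of higher degree.} Let $2\leq l<\ell$, and add $u_t(z-x_t)$ to $U_t(z)$ for $1\leq t\leq q_0$, where $u_t\in\mathrm{Pol}_{l+1}$. Let $\psi(y,y')$ be the linear part of the critical chain; it identifies the space of pairs $(y,y')$ with $\cJ$. The critical chain changes by $-J^{-1}(\nabla u_t(\psi_t))_t+O_{l+1}$. Hence $F_{S_*}$ and $\Lambda(g)$ change by
\[\sum_tu_t(\psi_t)+O_{l+2}\qquad\text{and}\qquad-\sum_t\big\langle\nabla u_t(\psi_t),(J^{-1}f(g))_t\big\rangle+O_{l+1},\]
respectively. As $\Theta_l$ is onto, we can remove the terms of degree $l+1$ of $F_{S_*}$ and the terms of degree $l$ of all $\Lambda(g)$, $g\in\cP$, without altering the lower ones. Doing this for $l=2,\dots,\ell-1$ in turn finishes the proof.
\end{proof}

\subsection{Profiles}

We next join the polynomials $U_t$ into a single function, the \emph{profile} of the pattern.

\begin{lemma}\label{lem:profile}
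For each pattern there are $\sigma,\Delta,C>0$ and $U\in C_c^\infty(\operatorname{int}B_1\setminus\{0\})$, with $U\geq-14$ and $U=U_t$ on the disjoint balls $x_t+B_\sigma$, such that $S_U(z,z')=S_*(z,z')+U(z)+10$ has the following properties.
\begin{enumerate}
\item The sums $\sum_{i<l}S_U(z_i,z_{i+1})$ over all finite chains in $B_1$ are bounded below.
\item If $l\geq1$ and $z_0,z_l\in x_0+B_\sigma$, then
\[X=\sum_{i<l}S_U(z_i,z_{i+1})-\partial v(z_0-x_0,z_l-x_0)\geq0.\]
If $X<\Delta$, then $N\mid l$. If moreover $l=N$, then for all $t$
\[|z_t-x_t|\leq C\big(\sqrt X+|z_0-x_0|+|z_N-x_0|\big).\]
\item For $S$ close to $S_*$ in $C^2$, the function $W_S$ is uniformly convex in the interior variables on the product of these balls.
\end{enumerate}
For soft patterns, the constants are independent of $\kappa$.
\end{lemma}

\begin{proof}
Let $Z_t=x_t+B_{2\sigma}$. The function $W_{S_*}-\partial v(z_0-x_0,z_N-x_0)$ has a nondegenerate minimum, equal to $0$, at $\mathbf x$. For small $\sigma$ it is therefore nonnegative on $\prod Z_t$, and item 3 holds there. For soft patterns it is quadratic, so this puts no restriction on $\sigma$.

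Using a partition of unity, choose $U$ equal to $U_t$ on $x_t+B_\sigma$, at least $U_t$ on $Z_t$, and nonnegative outside $\bigcup Z_t$. On $Z_t$ we have $U\geq U_t(x_t)-C\sigma\geq-14$. This bound is uniform for soft patterns because $D^2U_t\geq-4I$.

Let $b(z)=b_t$ on $Z_t$ and $b(z)=4+\max_t b_t$ elsewhere, and put $\hat S=S_U+\partial b$. Call a pair \emph{regular} if it lies in some $Z_t\times Z_{t+1}$. We claim that $\hat S\geq4\Delta$ on irregular pairs, for some $\Delta>0$ independent of small $\sigma$. If both points are in $\bigcup Z_t$, this follows from \eqref{eq:cycle}. If only the first one is, then $\hat S\geq1-C\sigma$. If the first one is not, then $\hat S\geq10-7$.

On regular pairs $\hat S\geq-C\sigma$, and the sum along a full regular turn from $Z_0$ to $Z_0$ is at least $\partial v$. By telescoping, any run of regular pairs has sum at least $-C'\sigma$. Take $\sigma$ so small that $C'\sigma$ and the oscillation of $v$ on $B_{2\sigma}$ are at most $\Delta$. A chain with $k$ irregular pairs then has
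\[\textstyle\sum\hat S\geq4k\Delta-(k+1)\Delta.\]
This proves item 1, and it gives $X\geq\Delta$ if $k\geq1$. If $k=0$, the chain consists of full turns, so $N\mid l$ and $X\geq0$. The last estimate of item 2 follows from uniform convexity and the Lipschitz bound on $z^{S_*}$.
\end{proof}

\subsection{Renormalization}

Let $r\geq4$. Write $S\in\cK_r(\varepsilon_1,\varepsilon_2)$ if $S=S_*+P+h$, where $P$ is a polynomial of degree less than $r$, $\|P\|_{C^r}\leq\varepsilon_1$ and $\|h\|_{C^r}\leq\varepsilon_2$. The domain will be $B_2\times B_2$ or $B_3\times B_3$. Fix a number $\lambda_*\leq1/100$ that is small relative to the uniform constants of the soft patterns.

\begin{lemma}\label{lem:step}
Let $S\in\cK_r(\varepsilon_1,\varepsilon_2)$ with $\varepsilon_1,\varepsilon_2$ small, and put $\varepsilon_3=\varepsilon_2+\varepsilon_1^2$. In each of the cases below,
\[F_S(y,y')=\kappa\lambda^2S'(y/\lambda,y'/\lambda)+\text{trivial},\qquad y,y'\in B_{3\lambda},\]
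where the trivial function has bounded degree and bounded coefficients.
\begin{enumerate}
\item For a fixed cancelling pattern of order $4r$ and all small $\lambda$,
\[S'\in\cK_r\big(C\lambda^{-1}\varepsilon_3,\ C\lambda^{r-2}\varepsilon_3+C\lambda^{4r-2}\big).\]
\item For a soft pattern and $\lambda=\lambda_*$, we have $S'\in\cK_r(C\varepsilon_1/\kappa,\ C\varepsilon_3/\kappa)$.
\end{enumerate}
The bounds are independent of $\lambda$ in the first case and of $\kappa$ in the second. The estimates also hold with $h$ and its successor measured in $C^{r+1}$, and then only the $C^r$ norm of $h$ needs to be small.
\end{lemma}

\begin{proof}
The equation for the critical chain of $S_*+P$ is smooth in all variables, including $P$, and its linearization at $P=0$ is invertible. Hence $F_{S_*+P}=F_{S_*}+\Lambda(P)+O(\varepsilon_1^2)$ in every $C^k$ norm, on a fixed neighborhood of $0$.

Adding $h$ perturbs this equation, and therefore its solution, by $O(\|h\|_{C^r})$ in $C^{r-1}$. Since
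\[dF_S=\big(\partial_1S(z_0^S,z_1^S)+\nabla U_0(z^S_0),\ \partial_2S(z_{N-1}^S,z_N^S)\big),\]
we obtain $F_S=F_{S_*}+\Lambda(P)+h_1$ with $\|h_1\|_{C^r}\leq C\varepsilon_3$. Upon one more differentiation, the derivatives of order $r+1$ of $h$ occur linearly, which gives the $C^{r+1}$ version. For soft patterns these bounds are uniform, because the $U_t$ are quadratic and $J^{-1}$ is bounded.

In the first case, apply Proposition \ref{prop:cancel}, split $h_1$ into its Taylor polynomial of degree $r-1$ and a remainder, and rescale; the constant term is trivial. In the second case the chain \eqref{eq:chain} is affine, so $\Lambda(P)$ is a polynomial of degree less than $r$ and of size $O(\varepsilon_1)$.
\end{proof}

\section{Continuous-time setting}\label{sec:continuous}

\subsection{The Lagrangian}

Take a circle inside a coordinate ball of $M$, with a tubular neighborhood $(\R/\Z)\times B_1$ and coordinates $(\theta,x)$. Let $\Omega$ be skew-symmetric with $e^\Omega=A$. Let $\nu>0$ satisfy $\cosh\nu=2$, and put $\beta=\nu^{-1}\sinh\nu$. In the tube, set
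\[L_0=\tfrac12(\dot\theta-1)^2+\tfrac\beta2\big(|\dot x-\dot\theta\,\Omega x|^2+\nu^2|x|^2\big).\]
Extend this to $TM$ in the form $\frac12|v-Y|^2+V_0$, using a smooth metric, a smooth vector field $Y$, and a smooth $V_0\geq0$ that vanishes only on the circle.

The Ma\~n\'e set depends on $\eta$ only through its class. We may thus assume that $\eta$ vanishes on the tube and depends linearly on $[\eta]$.

To each \emph{level} $j\geq0$ we assign a pattern, with profile $U^j$, length $N_j$, stiffness $\kappa_j$ and initial point $x_0^j$, together with a ratio $\lambda_j$. The levels are grouped in consecutive pairs called \emph{rounds}. A round with parameters $(r,\lambda)$ uses
\begin{itemize}
\item first, the cancelling pattern of order $4r$, with ratio $\lambda$;
\item then, the soft pattern of stiffness $\lambda^{r-5/2}$, with ratio $\lambda_*$.
\end{itemize}
For item \ref{it:finite} of Theorem \ref{thm:main}, all rounds are equal and $r=m+2$. For item \ref{it:smooth}, we put $m=2$, start with $r=4$, and vary the parameters as explained in Section \ref{sec:end}.

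Let $\delta=1/(4m+4)$. Starting from a small $\rho_0$, with $E_0=\rho_0^2$, $o_0=0$ and $T_0=1$, define
\[\rho_{j+1}=\lambda_j\rho_j,\quad E_{j+1}=\kappa_j\lambda_j^2E_j,\quad o_{j+1}=o_j+\rho_jx_0^j,\quad T_{j+1}=N_jT_j.\]
Put $w_j=\rho_j^{1+\delta}$ and $D_j=o_j+\rho_jB_1$. Fix $\chi\in C_c^\infty((1,2))$ with $\chi\geq0$ and $\int\chi=1$. Our Lagrangian is
\begin{equation}\label{eq:L}
L=L_0+\cU\,\dot\theta,\qquad\cU=\sum_{j\geq0}\cU_j,\qquad\cU_j=\frac{E_j}{w_j}\,\chi\Big(\frac\theta{w_j}\Big)\,U^j\Big(\frac{x-o_j}{\rho_j}\Big).
\end{equation}

Two conventions govern the parameters.
\begin{itemize}
\item[(C1)] In each round, $\lambda$ is sufficiently small in terms of $r$.
\item[(C2)] Each $\rho_j$ is sufficiently small in terms of the parameters of its round, and in terms of $\mathcal B$ in item \ref{it:smooth}.
\end{itemize}
By (C1), the balls $D_j$ are nested, $\lambda_j\leq1/100$, and $2w_{j+1}<w_j$. A round multiplies $\rho_j$ by $\lambda_*\lambda$, and it multiplies $E_j$ by $c_r\lambda^{r-1/2}$, where $c_r>0$ depends only on $r$. So (C1) also gives $\rho_j^r\leq E_j\leq\rho_j^2$, and it ensures that
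\begin{equation}\label{eq:halving}
\text{each round at least halves }E_j\rho_j^{-s}\text{ for every }s\leq r-\tfrac34 .
\end{equation}
On the other hand,
\begin{equation}\label{eq:norms}
\|\cU_j\|_{C^k}\leq C_k\|U^j\|_{C^k}\,E_j\,\rho_j^{-(k+1)(1+\delta)} .
\end{equation}
In item \ref{it:finite} we have $(m+1)(1+\delta)=r-\frac34$. Thus the series converges in $C^m$, and $L$ is a Tonelli Lagrangian of class $C^m$.

By (C2) we may assume that $\|U^j\|_{C^1}\leq\rho_j^{-\delta/4}$. Consequently $\|\cU\|_{C^0}\to0$ as $\rho_0\to0$, and the total impulse of the levels from $j$ on satisfies
\begin{equation}\label{eq:impulse}
\sum_{i\geq j}\int_0^1\sup_x|\partial_x\cU_i|\,d\theta\leq I_j:=2E_j\rho_j^{-1-\delta/4}.
\end{equation}
Also by (C2), a curve with $|dx/d\theta|\leq1$ that is outside $D_j$ at $\theta=0$ misses the supports of all $\cU_i$, $i\geq j$, during that turn.

Let $p=\partial L/\partial\dot x$. Near $x=p=0$, the orbits of $L+V$ with energy $\alpha$ and $\dot\theta>0$, parametrized by $\theta$, are the orbits of the time-periodic Hamiltonian $K-\cU$, where
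\[K=\langle p,\Omega x\rangle+1-\sqrt{1+2\alpha+2V-|p|^2/\beta+\beta\nu^2|x|^2}.\]
Their action is $\int p\,dx-(K-\cU)\,d\theta$. From now on we treat $\theta$ as time. All the orbits we use stay near $x=p=0$, and so satisfy $|dx/d\theta|\leq1$. Until Section \ref{sec:confinement}, $\alpha$ is just a small parameter, and all estimates are uniform in $V$ and $\alpha$.

\subsection{Bridges and arcs}

We say that \emph{level $j$ has bridges} if there is a $C^1$ family of orbits $\cO_j(\zeta,\zeta')$ of $K-\sum_{i<j}\cU_i$, defined on $[0,T_j]$ for $\zeta,\zeta'\in B_3$, with the following properties.
\begin{itemize}
\item The orbit goes from $x=o_j+\rho_j\zeta$ to $x'=o_j+\rho_j\zeta'$, and it lies outside $D_j$ at the integer times $0<\theta<T_j$.
\item Its action is $E_j\big(S_j(\zeta,\zeta')+\gamma_j\big)+u_j(x')-u_j(x)$. Here $\gamma_j$ is a constant, and $u_j$ is a polynomial with $|\nabla u_j|\leq\sum_{i<j}\rho_i^{1/2}$ on the complex ball of center $o_j$ and radius $4\rho_j$.
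\end{itemize}
By the first variation formula, the derivatives of the action give the momenta at the two ends.

For $V=\alpha=0$, the quadratic part of $K$ describes a rotating inverted oscillator, whose action over $[0,1]$ is
\[\frac{\beta\nu}{2\sinh\nu}\Big((|x|^2+|x'|^2)\cosh\nu-2\langle Ax,x'\rangle\Big)=S_*(x,x').\]
By the implicit function theorem, any two points near $0$ are joined in time $1$ by a unique small orbit of $K$. Let $\mathbf S_V(x,x')$ be its action. Thus level $0$ has bridges, with $u_0=0$, $\gamma_0=\mathbf S_0(0,0)/E_0$ and
\[\|S_0-S_*\|_{C^r}\leq C\big(|\alpha|+\rho_0+\rho_0^{-2}\|V\|_{C^r}\big).\]
We choose first a bound for $|\alpha|$, then $\rho_0$, and then $\varepsilon$, so that this is at most $\lambda^{3r}$ for the parameters of the first round.

\begin{proposition}\label{prop:round}
Suppose that a round with parameters $(r,\lambda)$ begins at level $j$, and that this level has bridges with $S_j\in\cK_r(\lambda^{2r},\lambda^{3r})$. Then levels $j+1$ and $j+2$ have bridges, with
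\[\|S_{j+1}-S_*\|_{C^r}\leq\lambda^{2r},\qquad S_{j+2}\in\cK_r\big((\lambda/2)^{2r},(\lambda/2)^{3r}\big).\]
In item \ref{it:smooth} of Theorem \ref{thm:main}, the decompositions $S_i=S_*+P_i+h_i$ also satisfy
\begin{equation}\label{eq:extra}
\|h_{j+2}\|_{C^{r+1}}\leq\tfrac12\big(\|h_j\|_{C^{r+1}}+\lambda^{3r}\big).
\end{equation}
\end{proposition}

\begin{proof}
We describe the passage from one level to the next, dropping the index $j$ from $o,\rho,E,w,u,U$. Let $S_j=S_*+P+h\in\cK_r(\varepsilon_1,\varepsilon_2)$.

\emph{The term $\cU_j$ acts as an instantaneous kick.} On $[0,2w]$ the terms $\cU_i$ with $i<j$ vanish. Let $\Phi$ and $\Phi^U$ be the flows of $K$ and of $K-\cU_j$ over this interval. At $\theta=0$, use the coordinates
\[x=o+\rho\zeta,\qquad p=\nabla u(x)+(E/\rho)\pi,\]
in which the symplectic form is $E\,d\pi\wedge d\zeta$. We claim that, for $|\zeta|\leq3$ and bounded $\pi$,
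\begin{equation}\label{eq:kick}
\Phi^{-1}\Phi^U(\zeta,\pi)=(\zeta,\pi+\nabla U(\zeta))+o(1)\quad\text{in }C^{r-1}\text{ as }\rho\to0.
\end{equation}

Let $\bar K$ be obtained from $K$ by replacing $V$ with its Taylor polynomial in $x$ of degree $r-1$ at $o$, and let $\bar\Phi_\theta$ be its flow. All derivatives of $\bar K$ in $(x,p)$ are bounded. By Cauchy's estimates, so are all derivatives of $(\zeta,\pi)\mapsto(x,p)$. Hence, for $0\leq\theta\leq2w$,
\[(x\circ\bar\Phi_\theta-o)/\rho=\zeta+O(w/\rho)\]
in every $C^k$ norm. Therefore $\bar\Phi_{2w}^{-1}\Phi^U$ is the flow over $[0,2w]$, for the form $d\pi\wedge d\zeta$, of the Hamiltonian
\[-w^{-1}\chi(\theta/w)\,U\big(\zeta+O(\rho^\delta)\big)+O(\rho^r/E),\]
with errors measured in $C^r$. The same holds for $\bar\Phi_{2w}^{-1}\Phi$, without the first term. Since $\rho^r\leq E$, the last term contributes $O(w)$ to the flows. This proves \eqref{eq:kick}.

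Now take a bridge $\cO_j(\tilde\zeta,\zeta')$, and continue it backwards from $\theta=2w$ to $\theta=0$ as an orbit of $K-\cU_j$. We call the result a \emph{kicked bridge}. It is an orbit of $K-\sum_{i\leq j}\cU_i$, because bridges avoid $D_j$ at intermediate integer times.

By \eqref{eq:kick}, its starting point is $\zeta=\tilde\zeta+o(1)$ in $C^{r-1}$. So each $(\zeta,\zeta')\in B_2\times B_2$ determines a unique kicked bridge. Its action has the same form as that of a bridge, with $S_j$ replaced by a function $\tilde S+U(\zeta)$. Reading off the end momenta gives
\[d\tilde S(\zeta,\zeta')=dS_j(\tilde\zeta,\zeta')+o(1)\quad\text{in }C^{r-1}.\]
Moreover $\tilde S=S_j$ when $|\zeta|=2$, where the kick is not felt. By (C2), it follows that $\tilde S\in\cK_r(\varepsilon_1,C\varepsilon_2+\lambda^{4r})$, with $C$ independent of the profile.

\emph{The new bridges.} Concatenate kicked bridges along the critical chain $z^{\tilde S}(\lambda_j\zeta,\lambda_j\zeta')$, which lies in the balls where $U=U_t$. Criticality means that the momenta match, so this is an orbit. We take it as $\cO_{j+1}(\zeta,\zeta')$. At intermediate integer times it lies outside $D_j$, or in one of the balls around $x_t$ with $t\neq0$. Hence it avoids $D_{j+1}$.

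Up to a constant and $\partial u_j$, its action is $E_jF_{\tilde S}(\lambda_j\zeta,\lambda_j\zeta')$. Lemma \ref{lem:step} provides $S_{j+1}$, and we absorb the trivial function into $\gamma_{j+1}$ and $u_{j+1}$. This changes $\nabla u_j$ by at most $CE_j/\rho_j\leq\rho_j^{1/2}$ on the complex ball.

\emph{One round.} Applying this twice, with the two cases of Lemma \ref{lem:step}, gives
\[S_{j+1}\in\cK_r(C\lambda^{3r-1},C\lambda^{4r-2}),\qquad S_{j+2}\in\cK_r(C\lambda^{2r+3/2},C\lambda^{3r+1/2}).\]
The constant is independent of $\lambda$, so (C1) yields the first assertion.

If $V\in\mathcal B$, the same proof gives \eqref{eq:kick} in $C^r$. The derivatives of order $r+1$ of $h$ occur linearly in those of $\tilde S$. The $C^{r+1}$ version of Lemma \ref{lem:step} then gives $\|h_{j+2}\|_{C^{r+1}}\leq C\lambda^{1/2}(\|h_j\|_{C^{r+1}}+\lambda^{3r})$, which implies \eqref{eq:extra}.
\end{proof}

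Assume from now on that every round begins as in Proposition \ref{prop:round}. For equal rounds this follows by induction.

An \emph{arc of level $j$} is an orbit of the full Hamiltonian $K-\cU$ on $[0,T_j]$ that coincides on $[2w_j,T_j]$ with a bridge of level $j$. Each bridge determines an arc by backward continuation. Put
\[\hat U^j(\zeta)=\sum_{i>j}\frac{E_i}{E_j}\,U^i\Big(\frac{o_j+\rho_j\zeta-o_i}{\rho_i}\Big).\]
This function is supported in $x_0^j+\lambda_jB_1$, and $\hat U^j\geq-15E_{j+1}/E_j$. It vanishes at the points of the cycle of level $j$, because the profiles vanish at $0$ and $o_i\notin D_{i+1}$.

\begin{lemma}\label{lem:arcs}
Any two points $x=o_j+\rho_j\zeta$ and $x'=o_j+\rho_j\zeta'$ of $D_j$ are joined by an arc of level $j$. Every such arc has action
\[E_j\Big(S_j(\zeta,\zeta')+U^j(\zeta)+\hat U^j(\zeta)+\gamma_j+O(\rho_j^{\delta/2})\Big)+u_j(x')-u_j(x).\]
\end{lemma}

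\begin{proof}
By \eqref{eq:impulse} and Gr\"onwall's inequality, an arc and its bridge differ on $[0,2w_j]$ by $O(I_j)$ in momentum and by $O(w_jI_j)$ in position. The latter is much smaller than $\rho_j$. The starting point of the arc depends continuously on that of the bridge, so Brouwer's theorem gives existence.

Let $(\tilde x,\tilde p)$ be the initial condition of the bridge. As the bridge is an orbit of $K$ on $[0,2w_j]$, the integrals of $p\,dx-K\,d\theta$ along the arc and the bridge over this interval differ by
\[-\langle\tilde p,x-\tilde x\rangle+O(w_jI_j^2).\]
Since $\tilde p=\nabla u_j(\tilde x)+O(E_j/\rho_j)$ and $D^2u_j=O(1/\rho_j)$, this equals $u_j(\tilde x)-u_j(x)+O(E_j\rho_j)$. Replacing $\tilde x$ by $x$ in $E_jS_j$ also costs $O(E_j\rho_j)$.

Finally, for $i\geq j$, the integral of $\cU_i\,d\theta$ along the arc is $E_iU^i((x-o_i)/\rho_i)+O(E_i\rho_i^{3\delta/4})$. Summing over $i$ gives the formula.
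\end{proof}

\subsection{Confinement of the minimizers}\label{sec:confinement}

Now let $\alpha$ be the critical value of $L+V-\eta$. The potential and the $1$-forms added to $L_0$ tend uniformly to $0$ with $\rho_0$ and $\varepsilon$. So $\alpha$ tends to the critical value of $L_0$, which is $0$, and the preceding results apply.

\begin{proposition}\label{prop:confine}
For each $j$, every semi-static curve of $L+V-\eta$ is a concatenation of arcs of level $j$ with endpoints in $D_j$.
\end{proposition}

\begin{proof}
\emph{Coarse localization.} A semi-static curve of $L_0$ has bounded action, so it comes arbitrarily close to the circle at arbitrarily large positive and negative times. Points of the circle can be joined with zero action. Hence the curve has zero action, and it is the periodic orbit $x=0$, $\dot\theta=1$.

Let $\rho_0,\varepsilon\to0$. The semi-static curves of $L+V-\eta$ have bounded speed, since $1$-forms do not contribute to the energy. By lower semicontinuity of the action, their locally uniform limits are semi-static for $L_0$, and thus equal to the periodic orbit. Away from $\theta=0$ their accelerations are bounded, so their velocities converge there too. By \eqref{eq:impulse} and the equations of $K-\cU$, they remain close to $x=p=0$ while crossing $[0,2w_0]$. So all semi-static curves stay in any prescribed neighborhood of $x=p=0$, with $\dot\theta>0$.

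\emph{Level $0$.} For small $\alpha$, the function $\mathbf S_0$ has a nondegenerate minimum at $(0,0)$. Also $\mathbf S_V=\mathbf S_0+O(\varepsilon)$, and we may take $\varepsilon\ll E_0$. Compare each turn of a semi-static curve with an orbit of $K$ as in Lemma \ref{lem:arcs}, using $w_0I_0=o(E_0)$. In units of $E_0$, a turn starting at $\rho_0\zeta$ has action at least
\[\gamma_0+U^0(\zeta)+\hat U^0(\zeta)-\tfrac1{10}.\]
An arc between points of $D_0$ has action at most $S_*(\zeta,\zeta')+\gamma_0+U^0(\zeta)+\hat U^0(\zeta)+\frac1{10}$.

The mean of $S_*+U^0$ along the cycle of level $0$ is $-10$, and closed curves have nonnegative action. So $\gamma_0\geq9$. Turns that start outside $D_0$ therefore have action at least $8$, and the curve visits $\{0\}\times D_0$ at arbitrarily large positive and negative times. If two consecutive visits are $l$ turns apart, comparison with a single arc gives $(l-1)(\gamma_0-\frac1{10})\leq4$. Hence $l=1$, and each turn is an arc of level $0$.

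\emph{From level $j$ to level $j+1$.} Let $z_i\in B_1$, $i\in\Z$, be the normalized endpoints of the arcs of level $j$ that form the curve. Use the notation of Lemma \ref{lem:profile} for the pattern of level $j$, and put
\[e=E_{j+1}/E_j,\qquad\gamma=\gamma_j-10,\qquad Z=x_0+\lambda_jB_1.\]
By Lemma \ref{lem:arcs}, in units of $E_j$ and up to $\partial u_j$, an arc from $z$ to $z'$ has action
\begin{equation}\label{eq:cost}
S_U(z,z')+\hat U^j(z)+\gamma
\end{equation}
with an error of at most $\varepsilon'=2\lambda^{2r}+C\rho_j^{\delta/2}$. The number $e$ is a constant times $\lambda^2$ or $\lambda^{r-5/2}$. So by (C1) and (C2) we have
\[N\varepsilon'\leq e/10,\qquad(16N+4)e<\Delta.\]

For $\zeta,\zeta'\in B_1$, a \emph{reference turn} is a concatenation of arcs along the chain $z^{S_*}(\lambda_j\zeta,\lambda_j\zeta')$. Along it, $\sum S_U-\partial v$ is within $e/10$ of $eS_*(\zeta,\zeta')$.

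Join the points of the cycle of level $j+1$ by reference turns. At these points $\hat U^j=eU^{j+1}$, and the mean of $S_*+U^{j+1}$ is $-10$. The resulting closed curve has nonnegative action, so $N\gamma\geq9e$.

On the other hand, the action of long segments of our curve is bounded, the sums of $S_U$ are bounded below, and $\hat U^j\geq-15e$. Thus
\begin{equation}\label{eq:gamma}
8e/N\leq\gamma-\varepsilon'\leq16e.
\end{equation}
For the same reason, since $\hat U^j$ vanishes outside $Z$, we have $z_i\in Z$ for arbitrarily large positive and negative $i$.

Let $z_0$ and $z_l$ be consecutive visits to $Z$, and let $X$ be as in Lemma \ref{lem:profile}. Compare the segment between them with one reference turn. The term $\hat U^j(z_0)$ is common to both, so \eqref{eq:cost} gives
\[X+(l-N)(\gamma-\varepsilon')\leq4e.\]
By \eqref{eq:gamma}, $X\leq(16N+4)e<\Delta$, so $N\mid l$. Since $X\geq0$, the same inequality then forces $l=N$ and $X\leq4e$. Hence $|z_t-x_t|\leq C\lambda_j<\sigma$ for all $t$.

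It remains to identify this segment. Its last $N-1$ arcs start outside $D_{j+1}$, so they are kicked bridges. On $[0,2w_{j+1}]$, replace the first arc by its backward continuation under $K$. It becomes a kicked bridge as well, starting in $x_0+\lambda_jB_2$. The momenta match at the junctions, so the endpoints form a critical chain of $W_{\tilde S}$. By the convexity in Lemma \ref{lem:profile}, this chain is $z^{\tilde S}$. The modified segment is therefore a bridge of level $j+1$, and the original one is an arc of level $j+1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:end}

Let $\Sigma$ be the intersection of the Ma\~n\'e set with $\{\theta=0\}$. It is a compact global cross-section. By Proposition \ref{prop:confine}, the orbit of a point of $\Sigma$ lies over $D_j$ at exactly one class of integer times modulo $T_j$. The negatives of these classes define a map
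\[\phi\colon\Sigma\to\varprojlim\Z/T_j\Z\]
that carries the return map to the odometer. It is continuous, because for each $j$ the preimages of the classes form a finite partition of $\Sigma$ into closed sets. It is onto, because the odometer is minimal.

To see that $\phi$ is injective, recall that a bridge of level $j+1$ coincides with bridges of level $j$ outside the intervals $[0,2w_j]+\Z$. The parameters of the latter are Lipschitz functions of the parameters of the former, with constant $C\lambda_j\leq\frac12$. Suppose that two orbits have the same image under $\phi$. Then, on $\frac14\leq\theta\leq\frac34$, they coincide with bridges of level $0$ whose parameters differ by $O(2^{-j})$ for every $j$. So the orbits are equal.

Thus the Ma\~n\'e set is a solenoid. This proves item \ref{it:finite}, where (C2) only requires $\rho_0$ to be small.

For item \ref{it:smooth}, we must choose the rounds so that each one begins as in Proposition \ref{prop:round}, (C2) holds, and $\cU$ is smooth. By that proposition, a round $(r,\lambda)$ may be followed by $(r,\lambda)$ or by $(r,\lambda/2)$.

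We claim that after finitely many such rounds we may also pass to $r+1$. At any fixed level, $\|h_j\|_{C^{r+1}}$ is bounded uniformly in $\alpha$ and $V\in\mathcal B$, since $h_j$ is obtained from $V$ by finitely many flows and nondegenerate implicit equations. By \eqref{eq:extra}, repeating the round $(r,\lambda)$ brings this norm below $2\lambda^{3r}$. Halving $\lambda$ enough times, with repetitions in between, therefore makes $\|S_j-S_*\|_{C^{r+1}}$ uniformly as small as we like. Fix $\lambda'$ satisfying (C1) for $r+1$. Once this norm is at most $(\lambda')^{3(r+1)}$, we may begin the round $(r+1,\lambda')$.

Proceed in this way, so that $r\to\infty$. Let $k(r)$ be the largest integer $k$ with $(k+1)(1+\delta)\leq r-\frac34$. Before the $i$-th change of parameters, repeat the current round $(r,\lambda)$ so many times that
\begin{itemize}
\item (C2) holds for the new parameters, and
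\item the sum of $\|\cU_j\|_{C^{k(r)}}$ over any number of subsequent rounds with the new parameters is at most $2^{-i}$.
\end{itemize}
The second condition can be met by \eqref{eq:halving} and \eqref{eq:norms}. As $k(r)\to\infty$, the series \eqref{eq:L} converges in $C^\infty$. The argument above now applies to all $V\in\mathcal B$ with $\|V\|_{C^4}<\varepsilon$. \qed

\section{Examples}

\begin{example}[Both forms of Ma\~n\'e's conjecture]
Take $L$ from item \ref{it:finite} of Theorem \ref{thm:main}, and let $m+2\leq k\leq\infty$. There is a nonempty open set of potentials in $C^k(M)$ for which a whole ball of cohomology classes has no periodic minimizer. So the conjecture for a prescribed class and its weak form both fail. On this open set the minimizing closed measure is unique, and the Mather, Aubry and Ma\~n\'e sets coincide, since a solenoid is uniquely ergodic and minimal.
\end{example}

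\begin{example}[Gevrey and analytic potentials]
Let $\mathcal X$ be a Banach space continuously embedded in $C^\infty(M)$, and apply item \ref{it:smooth} to its unit ball. We get a $C^\infty$ Lagrangian for which no potential near $0\in\mathcal X$ produces a periodic minimizer.

If $M$ is real-analytic, take for $\mathcal X$ the Gevrey space with norm $\sup_k\|V\|_{C^k}/(k!)^2$, computed in finitely many relatively compact analytic charts. The space $C^\omega(M)$, with its inductive limit topology, embeds continuously in $\mathcal X$. Hence the conjecture fails for this Lagrangian in the real-analytic topology as well.
\end{example}

\begin{example}[Stable lack of hyperbolicity]
The return map on a hyperbolic set is expansive, while an odometer is an isometry of an infinite compact space. So none of the Aubry sets above is hyperbolic in its energy level. In dimension at least three, the generic hyperbolicity proved in \cite{DST} for $C^2$ Lagrangians and $C^2$ potentials therefore fails for $C^4$ potentials.
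\end{example}

\end{document}
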